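\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\rnd}[1]{\lfloor #1\rceil}
\newcommand{\err}[1]{\langle #1\rangle}

\begin{document}

\title{Square-root cancellation on short arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{discrepancy} of a coloring $f\colon\ZZ\to\{-1,1\}$ on a finite arithmetic progression is the absolute value of the sum of $f$ over it. We construct a single coloring whose discrepancy is at most $(\log d)^{o(1)}\sqrt k$ on every progression of difference $d$ and length $k\leq(\log d)^{O(1)}$. Its monochromatic progressions have length $(\log d)^{o(1)}$, so the optimal power of $\log d$ in a problem of Cohen is zero. Beck obtained length $(1+o(1))\log_2d$ in 1980. It also follows that Erd\H{o}s' discrepancy analogue $N(k,k^\alpha)$ of the van der Waerden number is at most exponential in $k$ if and only if $\alpha\leq1/2$. The coloring is an infinite product, modeled on a recent construction of Campos, Fox, and Schildkraut.
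\end{abstract}

\section{Introduction}

The \emph{discrepancy} of a coloring $f\colon\ZZ\to\{-1,1\}$ on a $k$-term arithmetic progression ($k$-AP) $a,a+d,\ldots,a+(k-1)d$ is $|\sum_{t=0}^{k-1}f(a+td)|$. By van der Waerden's theorem \cite{vdW}, every coloring has discrepancy $k$ on some $k$-AP. Two problems in the collection of Erd\H{o}s and Graham \cite{EG} ask for how long large discrepancy can be postponed.

The first is due to Cohen (see also \cite[Problem 187]{Bloom}). How slowly can a function $F$ grow if a single coloring of the integers has, for all large $d$, no monochromatic progression of difference $d$ and length $F(d)$? Erd\H{o}s noted that $F(d)=O(d)$ is possible. In 1980, Beck \cite{Beck} reached $F(d)=(1+o(1))\log_2d$ by the probabilistic method. We know of no later improvement in the literature.

The second is due to Erd\H{o}s (see also \cite[Problem 176]{Bloom}). For $\ell\leq k$, let $N(k,\ell)$ be the least $N$ such that every coloring of $\{1,\ldots,N\}$ has discrepancy at least $\ell$ on some $k$-AP. He asked whether $N(k,\ell)$ is at most exponential in $k$, in particular for $\ell=\sqrt k$ and for $\ell$ linear in $k$. A random coloring gives $N(k,\ell)\geq\exp(\Omega(\ell^2/k))$.

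There has been recent progress at the endpoint $N(k,k)$, which is the two-color van der Waerden number. Campos, Fox, and Schildkraut \cite{CFS} proved $N(k,k)\geq(1-o(1))k2^{k-1}$ by taking a product of Berlekamp's colorings \cite{Berlekamp}. After Fox and Hunter \cite{FoxHunter} established superexponential growth for three colors, OpenAI \cite{OpenAI} proved $N(k,k)\geq k^{\Omega(k)}$. These results use a different coloring for each $k$ and concern only monochromatic progressions.

We give one coloring with nearly square-root cancellation at all scales. All logarithms without a base are natural. For large $d$, put
\[L(d)=\exp\Bigl(\sqrt{\log\log d\cdot\log\log\log d}\Bigr).\]
Note that $L(d)=(\log d)^{o(1)}$, while $e^{L(d)}$ grows faster than every power of $\log d$.

\begin{thm}\label{main}
There is a coloring $f\colon\ZZ\to\{-1,1\}$ such that, for all sufficiently large $d$, all $a\in\ZZ$, and all $1\leq k\leq e^{L(d)}$,
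\[\Bigl|\sum_{t=0}^{k-1}f(a+td)\Bigr|\leq L(d)^{25}\sqrt k.\]
\end{thm}

Taking $k=\lfloor L(d)^{50}\rfloor+1$ shows that the answer to Cohen's problem lies below every positive power of $\log d$. We do not determine its exact order of growth.

\begin{cor}\label{cohen}
There is a two-coloring of $\ZZ$ in which, for all sufficiently large $d$, every monochromatic progression of difference $d$ has at most $L(d)^{50}=(\log d)^{o(1)}$ terms.
\end{cor}

Theorem~\ref{main} also settles Erd\H{o}s' question for every power $\ell=k^\alpha$. As $\alpha$ crosses $1/2$, the growth jumps from polynomial to faster than the exponential of any polynomial.

\begin{cor}\label{threshold}
Fix $0<\alpha\leq1$. If $\alpha\leq1/2$, then $N(k,k^\alpha)=O(k^5)$. If $\alpha>1/2$, then there is $c>0$ such that $N(k,k^\alpha)\geq\exp\bigl(k^{c\log k/\log\log k}\bigr)$ for all sufficiently large $k$.
\end{cor}

The first assertion is a routine variant of Roth's second moment argument \cite{Roth}. We include it for completeness and claim no credit for it.

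Our starting point is the product construction of \cite{CFS}. Each factor there satisfies a short linear recurrence along every progression. When factors for distinct primes are combined, the orders add while the periods multiply, and a factor that varies along a progression cannot be canceled by the others. We follow this plan, with rounding of real numbers in place of finite fields. We also use the iterated sums of squares of Behrend \cite{Behrend} and Rankin \cite{Rankin}. Coloring labels at random, after counting their patterns with hyperplane arrangements, is a feature of \cite{OpenAI}. Polynomial bounds on the number of subwords of sequences built with the floor function are due to Adamczewski and Konieczny \cite{AK}. The main new ingredient is Lemma~\ref{test}, which carries out Rankin's iteration in a way that creates very few patterns.

\medskip
\noindent\textbf{AI Use.} The arguments and the text of this note were produced by Claude, an AI model.

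\section{The proof}

Throughout, $m_0$ is a sufficiently large absolute constant and $m\geq m_0$. Set
\[K_m=m^{5m};\qquad D_m=2^{m^{m^2}}.\]
The coloring will have one factor for each $m$, responsible for the differences in $[D_{m-1},D_m)$. That factor assigns random signs to the labels given by the next lemma.

\begin{lemma}\label{labels}
Let $K=K_m$. There is a map $\Phi_m$ from $\ZZ$ to a finite set of labels with the following properties.
\begin{enumerate}[(i)]
\item If $k\leq2^K$ and $D_{m-1}\leq d<D_m$, then no label occurs more than $K$ times on a $k$-AP of difference $d$.
\item For every $k\geq2$, there are at most $k^{K^{10}}$ distinct sequences $(\Phi_m(a+td))_{0\leq t<k}$ with $a,d\in\ZZ$.
\item The map $\Phi_m$ is constant on $[iD_{m-2}^2,(i+1)D_{m-2}^2)$ for each $i\in\ZZ$.
\end{enumerate}
\end{lemma}

Until Lemma~\ref{labels} is proved, we fix $m$ and write $n=m^m$ and $K=K_m=n^5$. For $A\in\RR$, let $\rnd A=\lfloor A+1/2\rfloor$ be the nearest integer and let $\err A=A-\rnd A$ be the rounding error.

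The labels will record the rounding errors in a short computation. A \emph{program} takes an integer input $y$ and builds a list of real numbers, called \emph{registers}, each of which is assigned a \emph{degree}. The first register is the number $1$ and has degree $0$. The others are appended by a finite sequence of instructions, chosen independently of $y$, of three kinds:
\begin{enumerate}[(a)]
\item Take a fixed real linear combination of registers of a common degree $e$. The result has degree $e$.
\item Multiply a register of degree $e$ by $y$. The result has degree $e+1$.
\item Round a register $A$ of degree $e\geq1$ to $\rnd A$. The result has degree $e$.
\end{enumerate}
The \emph{cost} of the program is the number of instructions of kinds (b) and (c). No degree exceeds the cost. The input $y$ \emph{passes} the program if $|\err A|\leq2^{-K}$ in every instruction of kind (c).

\begin{lemma}\label{test}
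There is a program of cost at most $K$ that no integer $y$ with $1\leq y\leq D_m^2$ passes.
\end{lemma}

Here is the idea. To show that a $b$-bit number $\xi$ is close to zero, we take $n$ distinct primes $q_i$ of about $b/n$ bits each and show that all of the $v_i=\err{\xi/q_i}$ are tiny. This is a statement about the single number $\sum v_i^2$, to a precision of only $O(b/n)$ bits, so we can recurse. Programs are not allowed to square a register. We therefore work with the operation of multiplying by $\xi$, and show that two uses of it suffice to multiply by $\sum v_i^2$, however many primes there are.

\begin{proof}[Proof of Lemma~\ref{test}]
A \emph{subroutine} $P$ is a program with a designated output register of positive degree. With the input $y$ understood, write $P(z)$ for the output when the first register is changed from $1$ to $z$. Another program may call $P$ on any of its registers $z$. Such a call raises all degrees inside $P$ by the degree of $z$, and adds the cost of $P$ to the total. For a given $y$, say that $P$ \emph{acts as $\xi$ at scale $b$} if $\xi$ is a real number with
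\[|\xi|\leq2^b\qquad\text{and}\qquad|P(z)-\xi z|\leq2^{-2b}\quad\text{for all integers $z$ with }|z|\leq2^{2b}.\]
We prove the following by induction on $j=0,1,\ldots,m$.

\medskip
\noindent\textbf{Claim.} \emph{Let $P$ be a subroutine of cost $\kappa$, and let $b$ be a real number with $1\leq b\leq n^{j+2}$. There is a program $T(P,b)$ of cost at most $m^{3j}(\kappa+2n+1)$ with the following property. If $y$ passes $T(P,b)$, and $P$ acts as $\xi$ at scale $b$ for this $y$, then $|\xi|<1$.}
\medskip

If $b\leq n^2$, which covers the case $j=0$, let $T(P,b)$ compute $2^{-b-2}P(1)$ and round it. When $P$ acts as $\xi$ at scale $b$, this number has absolute value less than $1/2$. Passing then gives $|P(1)|\leq2^{b+2-K}\leq1/4$, so $|\xi|\leq1/2$.

Now let $b>n^2$, and put $\beta=b/n+1$. As $\beta>n$, the prime number theorem provides distinct primes $q_1,\ldots,q_n$ in $(2^\beta,2^{\beta+1})$. Their product $Q$ satisfies $2^{b+n}<Q<2^{b+2n}$. Let $S$ be the set of numbers of the form $(21/20)^in$, with $i\geq0$ an integer, that are less than $\beta+2$. Then
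\[|S|\leq21\log b\leq21(m+2)m\log m\leq m^3/3.\]
For $s\in S$, define a subroutine $P_s$ by
\[u_i=\bigl\lfloor2^{3s/2}\err{P(z)/q_i}\bigr\rceil;\qquad Z=\sum_{i=1}^n\frac Q{q_i}u_i;\qquad P_s(z)=2^{3s/5}\err{P(Z)/Q}.\]
Each linear combination here involves registers of a single degree. There are two calls to $P$ and $2n+1$ further roundings, so $P_s$ has cost $2\kappa+2n+1$. Also, $1\leq s/10\leq b/n\leq n^{j+1}$, so the induction hypothesis supplies a program $T(P_s,s/10)$.

Let $T(P,b)$ compute $P(1)$, round each of the numbers $P(1)/q_i$, and then run $T(P_s,s/10)$ for every $s\in S$. Its cost is at most
\[\kappa+n+\frac{m^3}3\cdot m^{3(j-1)}\cdot2(\kappa+2n+1)\leq m^{3j}(\kappa+2n+1).\]

Suppose that $y$ passes $T(P,b)$ and that $P$ acts as $\xi$ at scale $b$. Put $v_i=\err{\xi/q_i}$, and let $\|v\|$ be the Euclidean norm of $(v_1,\ldots,v_n)$. The roundings of $P(1)/q_i$ show that $|v_i|\leq2^{-K}+2^{-2b}$, and so $\|v\|\leq2^{-n}$. We will show that, for each $s\in S$,
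\begin{equation}\label{eq:shrink}
\|v\|\leq2^{-s}\quad\Longrightarrow\quad\|v\|\leq2^{-21s/20}.
\end{equation}

Assume $\|v\|\leq2^{-s}$, and consider the computation of $P_s(z)$ for an integer $z$ with $|z|\leq2^{s/5}$. Note that $n\leq s\leq b/2$. Modulo $1$, the number $P(z)/q_i$ is within $2^{-2b}$ of $zv_i$. Since $|zv_i|\leq2^{-4s/5}$, we get $|\err{P(z)/q_i}-zv_i|\leq2^{-2b}$. Consequently,
\[u_i=2^{3s/2}zv_i+\eta_i\qquad\text{with }|\eta_i|\leq1.\]
In particular, $|u_i|\leq2^{7s/10}+1\leq2^{s-2}<q_i$. So $Z$ is an integer with $|Z|\leq nQ\leq2^{2b}$, and $P(Z)/Q$ is within $2^{-2b}$ of
\[\frac{\xi Z}Q=\sum_{i=1}^nu_i\frac\xi{q_i}\equiv\sum_{i=1}^nu_iv_i=2^{3s/2}z\|v\|^2+\sum_{i=1}^n\eta_iv_i\pmod1.\]
The two terms on the right have absolute values at most $2^{-3s/10}$ and $n2^{-s}$, both less than $1/8$. Hence
\[\Bigl|\err{P(Z)/Q}-2^{3s/2}z\|v\|^2\Bigr|\leq n2^{-s}+2^{-2b}\leq2^{-4s/5}.\]
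Put $\xi_s=2^{21s/10}\|v\|^2$, so that $0\leq\xi_s\leq2^{s/10}$. Multiplying the last inequality by $2^{3s/5}$ gives $|P_s(z)-\xi_sz|\leq2^{-s/5}$. Thus $P_s$ acts as $\xi_s$ at scale $s/10$. Since $y$ passes $T(P_s,s/10)$, we conclude that $\xi_s<1$, which proves \eqref{eq:shrink}.

Applying \eqref{eq:shrink} to the elements of $S$ in increasing order yields $\|v\|\leq2^{-\beta-2}$. So $q_i|v_i|<1/2$ for every $i$, which means that $\rnd\xi$ is a multiple of every $q_i$. The primes are distinct, so $Q$ divides $\rnd\xi$. As $|\rnd\xi|\leq2^b+1<Q$, we have $\rnd\xi=0$. This proves the claim.

Finally, apply the claim with $j=m$, $b=n^{m+2}$, and $P(z)=yz$. This subroutine has cost $1$, and it acts as $y$ at scale $b$ whenever $|y|\leq2^b$. The resulting program has cost at most $n^3(2n+2)\leq K$, and $2^b\geq2^{2n^m}=D_m^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{labels}]
Let $R=2^{K^5}$. Given $x\in\ZZ$, put $A_0=x/D_{m-1}$ and run the program of Lemma~\ref{test} on the input $y=\rnd{A_0}$. Let $A_1,\ldots,A_r$ be the registers that it rounds, in order, so $r\leq K$. Define
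\[\Phi_m(x)=\bigl(\lfloor R\err{A_0}\rfloor,\lfloor R\err{A_1}\rfloor,\ldots,\lfloor R\err{A_r}\rfloor\bigr).\]
This map takes finitely many values. Since $R$ is even, for any real $A$ the integer $\lfloor RA\rfloor$ determines both $\rnd A$ and $\lfloor R\err A\rfloor$. In particular, $\Phi_m(x)$ depends only on $\lfloor Rx/D_{m-1}\rfloor$. As $D_{m-1}/R$ and $D_{m-2}^2$ are powers of two and the former is larger, (iii) follows.

\medskip
\noindent\emph{Proof of (i).} Suppose that $\Phi_m(a+td)$ is the same for all $t$ in a set $I\subseteq\{0,\ldots,k-1\}$ of size $K+1$. We will find an input that passes the program. Regard $A_0$, $y$, and all registers as functions of $t\in I$. Identify each function $g\colon I\to\RR$ with its interpolating polynomial of degree at most $K$, and let $[g]_e$ be the coefficient of $t^e$. Put
\[\Delta=\prod_{t,t'\in I,\ t<t'}(t'-t),\qquad\text{so that}\qquad1\leq\Delta\leq2^{K^3}\leq D_m.\]
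If $g$ is integer-valued on $I$, then $\Delta[g]_e\in\ZZ$ for all $e$, by Cramer's rule. Each function $\err{A_i}$ is within $1/R$ of a constant on $I$, and the coefficients of the Lagrange basis polynomials have absolute value at most $k^K$. Therefore
\begin{equation}\label{eq:coeff}
\bigl|[\err{A_i}]_e\bigr|\leq(K+1)k^K/R\leq2^{-K}\Delta^{-K}\qquad\text{for all }e\geq1.
\end{equation}

Suppose that $A_i$ is a polynomial of degree at most $e$, where $1\leq e\leq K$. For $j>e$, the coefficient $[\rnd{A_i}]_j=-[\err{A_i}]_j$ lies in $\Delta^{-1}\ZZ$, so it vanishes by \eqref{eq:coeff}. Using \eqref{eq:coeff} once more, we obtain
\begin{equation}\label{eq:round}
\deg\rnd{A_i}\leq e;\qquad\Delta^e[\rnd{A_i}]_e\in\ZZ;\qquad\bigl|\Delta^e[A_i]_e-\Delta^e[\rnd{A_i}]_e\bigr|\leq2^{-K}.
\end{equation}
The case $i=0$, $e=1$ shows that $y$ is a polynomial of degree at most $1$, and that $y^*=\Delta[y]_1$ is the integer nearest to $\Delta d/D_{m-1}$. In particular, $1\leq y^*\leq D_m^2$.

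We now show, by induction along the program, that each register $A$ of degree $e$ is a polynomial of degree at most $e$, and that $\Delta^e[A]_e$ is the value of this register on the input $y^*$. This holds for the first register and is preserved by instructions of kind (a). For kind (b), the product $yA$ has degree at most $e+1\leq K$, and $\Delta^{e+1}[yA]_{e+1}=y^*\cdot\Delta^e[A]_e$. For kind (c), it follows from \eqref{eq:round}, which also shows that the rounding error on the input $y^*$ is at most $2^{-K}$ in absolute value. So $y^*$ passes the program, contradicting Lemma~\ref{test}.

\medskip
\noindent\emph{Proof of (ii).} Now let $a$ and $d$ be arbitrary, and regard $A_0$, $y$, and all registers as functions of $t\in\{0,\ldots,k-1\}$. We define integer-valued functions $\gamma_{-1}=1,\gamma_0,\ldots,\gamma_r$ in turn. Let $G_0$ be the list $(1,t)$. For $i\geq1$, let $G_i$ be the list of functions
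\begin{equation}\label{eq:list}
t^\mu\gamma_0^\nu\gamma_j\qquad(\mu,\nu\geq0,\quad\mu+\nu\leq K,\quad-1\leq j<i).
\end{equation}
Each list has at most $K^3$ entries. Write $A_i=\sum_{g\in G_i}\theta_gg$ with real coefficients, and set
\[B_i=\sum_{g\in G_i}(\theta_g-\lfloor\theta_g\rfloor)g;\qquad\gamma_i=\rnd{B_i}.\]
The entries of $G_i$ are integer-valued, so
\begin{equation}\label{eq:split}
\rnd{A_i}=\gamma_i+\sum_{g\in G_i}\lfloor\theta_g\rfloor g;\qquad\err{A_i}=\err{B_i}.
\end{equation}
We must check that $A_i$ does lie in the span of $G_i$. This is clear for $i=0$, and \eqref{eq:split} then puts $y$ in the span of $1,t,\gamma_0$. By induction along the program, a register of degree $e$ created before the rounding of $A_i$ is a combination of the functions \eqref{eq:list} with $\mu+\nu\leq e$. Indeed, instructions of kind (a) preserve this property, and multiplication by $y$ raises $\mu+\nu$ by at most one. For kind (c), we choose the coefficients $\theta_g$ from such a combination and apply \eqref{eq:split}.

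Next, we have $|B_0|,|\gamma_0|\leq k$. Since $K^3k^K\leq k^{2K}$, induction gives $|B_i|,|\gamma_i|\leq k^{2Ki+1}$. So $|RB_i|\leq W$ for all $i$, where $W=Rk^{2K^2+1}$.

We count the possible functions $\lfloor RB_0\rfloor,\ldots,\lfloor RB_r\rfloor$ one at a time. The functions before $\lfloor RB_i\rfloor$ determine $\gamma_0,\ldots,\gamma_{i-1}$, and hence $G_i$. Once $G_i$ is fixed, $\lfloor RB_i\rfloor$ is determined by which of the half-spaces
\[\Bigl\{\omega\in\RR^{G_i}:R\sum_{g\in G_i}\omega_gg(t)\geq h\Bigr\}\qquad(0\leq t<k,\quad h\in\ZZ,\quad|h|\leq W)\]
contain the coefficient vector of $B_i$. Any $H$ hyperplanes cut $\RR^p$ into at most $\sum_{j\leq p}\binom Hj\leq(H+1)^p$ open regions \cite[Section~6.1]{Matousek}. The same bound holds for the number of membership patterns in $H$ closed half-spaces: choose a point for each pattern, and enlarge the half-spaces slightly so that no chosen point lies on a boundary. Here $p\leq K^3$ and $H+1=k(2W+1)+1\leq k^{2K^5}$. So there are at most $k^{2K^8}$ choices at each step, and at most $k^{2K^8(K+1)}\leq k^{K^{10}}$ in total. By \eqref{eq:split}, these functions determine the sequence of labels.
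\end{proof}

We can now take the product. Properties (ii) and (iii) ensure that the other factors have too few patterns to cancel the one responsible for a given difference.

\begin{proof}[Proof of Theorem~\ref{main}]
For each $j\geq m_0$ and each label $\lambda$ of $\Phi_j$, choose a sign $h_j(\lambda)\in\{-1,1\}$ uniformly and independently. For $M\geq m_0$, let
\[f_M(x)=\prod_{j=m_0}^Mh_j(\Phi_j(x)).\]
Fix $m$ with $m_0\leq m\leq M$, write $K=K_m$, and fix $2\leq k\leq2^K$. Condition on all $h_j$ with $j\neq m$. For a $k$-AP with difference $d\in[D_{m-1},D_m)$, we have
\begin{equation}\label{eq:sum}
\sum_{t=0}^{k-1}f_M(a+td)=\sum_{t=0}^{k-1}\sigma_th_m(\lambda_t),
\end{equation}
where $\lambda_t=\Phi_m(a+td)$ and $\sigma_t$ is the product of the other factors at $a+td$.

The progression has diameter less than $D_m^2$, so it meets at most two of the intervals $[iD_m^2,(i+1)D_m^2)$. By (iii), every factor with $j\geq m+2$ is constant on each of these intervals. The product of those factors therefore changes sign at most once along the progression, and has at most $2k$ patterns. Applying (ii) to the remaining factors, the number of pairs of sequences $(\sigma,\lambda)$ that arise is at most
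\[2k\prod_{j=m_0}^{m+1}k^{K_j^{10}}\leq k^{K^{11}}\leq2^{K^{12}},\]
where we used $K_{m+1}\leq(e(m+1))^5K$. This family of pairs does not depend on $h_m$.

Fix one such pair, and group the terms of \eqref{eq:sum} by label. By (i), the result is a linear combination of independent random signs in which the squares of the coefficients sum to at most $Kk$. By Hoeffding's inequality, its absolute value exceeds $K^7\sqrt k$ with probability at most $2e^{-K^{13}/2}$. A union bound over pairs, over $k$, and over $m$ gives total probability at most
\[\sum_{m\geq m_0}2^{K_m^{12}+K_m+1}e^{-K_m^{13}/2}<1.\]
So for each $M$ there is a choice of $f_M$ satisfying
\begin{equation}\label{eq:final}
\Bigl|\sum_{t=0}^{k-1}f_M(a+td)\Bigr|\leq K_m^7\sqrt k\qquad(a\in\ZZ,\quad D_{m-1}\leq d<D_m,\quad1\leq k\leq2^{K_m})
\end{equation}
for all $m_0\leq m\leq M$, the case $k=1$ being trivial. Some subsequence of these colorings converges pointwise, and its limit $f$ satisfies \eqref{eq:final} for every $m\geq m_0$.

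If $D_{m-1}\leq d<D_m$, then $\log\log d=(1+o(1))m^2\log m$ and $\log\log\log d=(2+o(1))\log m$. Hence $K_m=L(d)^{5/\sqrt2+o(1)}$. As $35/\sqrt2<25$, we have $K_m^7\leq L(d)^{25}$ and $2^{K_m}\geq e^{L(d)}$ for large $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{threshold}]
First let $\alpha=1/2+\varepsilon$ with $\varepsilon>0$. Put $c=\varepsilon^2/2000$ and $N=\lceil\exp(k^{c\log k/\log\log k})\rceil$. Uniformly for $N\leq d\leq N^2$, we have $L(d)=k^{\sqrt{2c}+o(1)}$. For large $k$, this gives $k\leq e^{L(d)}$ and $L(d)^{25}<k^\varepsilon$. With $f$ as in Theorem~\ref{main}, the coloring $x\mapsto f(Nx)$ thus has discrepancy less than $k^\alpha$ on every $k$-AP in $\{1,\ldots,N\}$. So $N(k,k^\alpha)>N$.

For $\alpha\leq1/2$, suppose that a coloring $g$ of $\{1,\ldots,N\}$ has discrepancy less than $\sqrt k$ on every $k$-AP. Extend $g$ by zero to $\ZZ$, and define
\[\rho(h)=\sum_{x\in\ZZ}g(x)g(x+h);\qquad E_d=\sum_{x\in\ZZ}\Bigl(\sum_{t=0}^{k-1}g(x+td)\Bigr)^2=\sum_{0\leq t,t'<k}\rho((t-t')d).\]
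Let $H=2k^2$. For every integer $h$, we have $\sum_{i,j=1}^H\rho((i-j)h)=\sum_x\bigl(\sum_{i=1}^Hg(x+ih)\bigr)^2\geq0$. Keeping only the terms with $t=t'$, we get $\sum_{i,j=1}^HE_{i-j}\geq kH^2N$.

On the other hand, $E_0=k^2N$. For $0<|d|<H$, each progression inside $\{1,\ldots,N\}$ contributes an integer less than $k$ to $E_d$, and at most $2kH$ other progressions of difference $d$ meet this interval. So $E_d\leq(k-1)N+2k^3H$. Dividing by $H^2$, we find
\[kN\leq k^2N/H+(k-1)N+2k^3H,\]
which gives $N\leq8k^5$.
\end{proof}

The following remarks concern the reach of the method.

\begin{remark}
The jump in Corollary~\ref{threshold} takes place within a factor $k^{o(1)}$ of $\sqrt k$. Taking $N=k^k$ in its proof shows that, for large $k$,
\[N\Bigl(k,\sqrt k\exp\bigl(26\sqrt{\log k\log\log k}\bigr)\Bigr)>k^k.\]
Our argument does not decide whether $N(k,C\sqrt k)$ is at most exponential for every constant $C$.
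\end{remark}

\begin{remark}
The count in Lemma~\ref{labels}(ii) depends on the rule that a register may be multiplied only by the input. Because of this rule, each function in \eqref{eq:list} contains at most one of $\gamma_1,\ldots,\gamma_r$, and each rounding adds only $O(K^2)$ entries to the list. This is the counterpart of the orders of the recurrences adding in \cite{CFS}. Squaring registers directly, as in \cite{Rankin}, could square the length of the list at every level of the recursion.
\end{remark}

\begin{remark}
Progressions longer than $e^{L(d)}$ can be cut into pieces covered by Theorem~\ref{main}. So, as $d\to\infty$, each color occupies a proportion $1/2+o(1)$ of every progression of difference $d$ and length at least $L(d)^{51}$. We do not know whether one coloring can have discrepancy $O_\varepsilon\bigl(k^{1/2+\varepsilon}(\log2d)^\varepsilon\bigr)$, for every $\varepsilon>0$, with no restriction on $k$.
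\end{remark}

\end{document}
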